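\documentclass[a4paper,11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb,hyperref}
\usepackage[mathscr]{eucal}
\usepackage[all]{xy}

\newcommand{\Z}{\mathbb{Z}}\newcommand{\Q}{\mathbb{Q}}\newcommand{\R}{\mathbb{R}}\newcommand{\C}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_\mathrm{m}}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}\newcommand{\SO}{\mathrm{SO}}\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}\newcommand{\GSp}{\mathrm{GSp}}\newcommand{\Spin}{\mathrm{Spin}}\newcommand{\GSpin}{\mathrm{GSpin}}
\newcommand{\Hom}{\mathrm{Hom}}\newcommand{\Ind}{\mathrm{Ind}}\newcommand{\Res}{\mathrm{Res}}
\newcommand{\tr}{\mathrm{tr}\,}\newcommand{\WD}{\mathrm{WD}}\newcommand{\disc}{\mathrm{disc}}
\newcommand{\sA}{\mathscr{A}}\newcommand{\sB}{\mathscr{B}}

\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[subsection]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
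\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[proposition]{Example}
\newtheorem{remark}[proposition]{Remark}

\title{L-packets of the odd spin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct a local Langlands correspondence for the spin group of an odd-dimensional quadratic space over a $p$-adic field, by restriction from the general spin group, and we show that it satisfies the multiplicity formula conjectured by Adler and Prasad. The main point is to identify the $2$-cocycle given by the self-twists of a representation with the one given by its non-abelian $S$-group. We deduce this from character identities for endoscopy twisted by a quadratic character. There is no condition on $p$, on the quadratic form, or on the representation. We also give examples of higher multiplicities for split groups.
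\end{abstract}

\tableofcontents

\section{Introduction}
Let $G$ be a connected reductive group over a non-archimedean local field $F$ of characteristic zero, and let $G^\sharp$ be its derived group. Every irreducible representation of $G^\sharp(F)$ occurs in the restriction of an irreducible representation $\pi$ of $G(F)$. The decomposition of $\pi|_{G^\sharp}$ is governed by a central extension
$$1\to\C^\times\to S(\pi)\to X(\pi)\to 1 .$$
Here $X(\pi)$ is the group of characters $\eta$ of $G(F)/G^\sharp(F)$ with $\eta\pi\simeq\pi$, and $S(\pi)$ consists of the operators realizing these isomorphisms. The restriction is multiplicity-free exactly when the extension splits.

On the dual side, an L-parameter $\phi$ of $G$ projects to an L-parameter $\phi^\sharp$ of $G^\sharp$. Write $\sA_\phi$ and $\sB_\phi$ for the component groups attached to $\phi$ and $\phi^\sharp$ in \cite{Ar06}. The two L-packets should consist of representations $\pi(\phi,\epsilon)$ and $\pi^\sharp(\phi^\sharp,\rho)$, indexed by irreducible representations of these groups. Adler and Prasad \cite[Conjecture 1]{AP19} conjectured that
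\begin{equation}\label{eqn:AP}
\dim\Hom_{G^\sharp}\big(\pi^\sharp(\phi^\sharp,\rho),\pi(\phi,\epsilon)\big)=\dim\Hom_{\sA_\phi}(\epsilon,\rho).
\end{equation}
Closely related formulations are due to Choiy \cite{Ch19} and Solleveld \cite{So20}. One can always define the packets of $G^\sharp$ by restriction. Until $S(\pi)$ has been determined, however, one does not even know that they have the predicted number of elements.

For the inner forms of $\SL(N)$, the extension $S(\pi)$ was determined by Labesse and Langlands \cite{LL79} when $N=2$, and by Hiraga and Saito \cite{HS12} in general. Chao and Li \cite{CL14} studied its behaviour under parabolic induction, and compared it with the dual extension in order to compute $R$-groups and their cocycles. For the symplectic groups the extension splits, and the comparison with the similitude groups is made in \cite{GT10,Xu16}; the inner form of $\Sp(4)$ is treated in \cite{Ch17}. For general groups, \eqref{eqn:AP} is known for special families, such as the unipotent representations \cite{So20} and Kaletha's supercuspidal packets \cite{BM}.

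The spin groups present a further difficulty. Take $G=\GSpin(V)$ and $G^\sharp=\Spin(V)$ with $\dim V=2n+1$. The packets of $G$ are not singletons, and \eqref{eqn:AP} predicts that the class of $S(\pi)$ varies within a packet, even when $G$ is split. Whittaker models detect only one member. The recent preprint \cite{Pre26} gives sufficient conditions for a discrete series representation of the split group $\GSpin(2n+1)$ to restrict without multiplicities.

In this article we apply the comparison of central extensions of \cite{HS12,CL14} to this pair. For every $F$ and every $V$ of odd dimension, Theorem \ref{prop:main} provides
\begin{enumerate}
\item an identification of $S(\pi(\phi,\epsilon))$ with the push-forward by $\epsilon$ of the stabilizer of $\epsilon$ in $\sB_\phi$;
\item a parametrization of all irreducible representations of $\Spin(V)$ by pairs $(\phi^\sharp,\rho)$, for which \eqref{eqn:AP} holds;
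\item an explicit formula for the multiplicities in terms of $(\phi,\epsilon)$.
\end{enumerate}
Representations that are non-trivial on the kernel of $\Spin(V)\to\SO(V)$ are included. The packets are canonical, and their internal labelling involves the same kind of choice as in \cite{HS12}. Remark \ref{rem:limits} states what we do not prove.

The extension $S(\pi)$ is determined by the commutators of the operators attached to pairs of self-twists $\eta,\omega$. Such a commutator is the eigenvalue of multiplication by $\eta$ on the $\omega$-twisted character of $\pi$. The idea of reading off this eigenvalue by endoscopy comes from \cite{HS12}; endoscopy twisted by a character is also the main tool of \cite{Xu16}. In our situation the elliptic endoscopic groups of $(G,\omega)$ are built from an odd orthogonal group over a quadratic extension and a unitary group. The twisted character of $\pi(\phi,\epsilon)$ turns out to be a Fourier coefficient of a family of transfers from these groups, indexed by a coset of $\sA_\phi$ in $\sB_\phi$. Multiplication by $\eta$ acts on the family by conjugation in $\sB_\phi$, which produces the dual commutator.

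The character identities are proved by the global method of Arthur \cite[Chapter 6]{Ar13}. Only $\omega$ has to be globalized, and not $\eta$. The discrete packets of the split group $\GSpin(2n+1)$ are due to M{\oe}glin \cite{Moe14}; see also \cite{GT19} for $n=2$, and \cite{AMS} for a parametrization by Hecke algebras. We need the endoscopic labelling of these packets with exact signs, on both forms of $G$, so we derive it along the way.

We use the stabilization of the twisted trace formula \cite{MW16} and the endoscopic classifications \cite{Ar13,Mok15,Is24}. The results assumed in those works have now been supplied in \cite{AGIKMS,HD26}.

\paragraph{Organization of this article}
In \S\ref{sec:prelim} we introduce the two extensions to be compared. In \S\ref{sec:transfer} we define the endoscopic transfers and list the cases in which they are known. The global constructions occupy \S\ref{sec:global}. They are applied to the discrete series in \S\ref{sec:identities}, and \S\ref{sec:induction} passes to all irreducible representations. The main theorem and the examples are in \S\ref{sec:spin}.

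\section{Preliminaries}\label{sec:prelim}
\subsection{Conventions}
\paragraph{Local fields}
The field $F$ is local of characteristic zero. It is non-archimedean except in \S\ref{sec:transfer}. We put $\WD_F=W_F\times\SU(2)$, or $\WD_F=W_F$ in the archimedean case, and we identify the characters of $F^\times$ and $W_F$. A character $\chi$ is a square if and only if $\chi(-1)=1$. For a quadratic extension $E/F$, we write $\chi_E=\chi\circ N_{E/F}$ and denote Galois conjugation by $\tau\mapsto\tau^c$.

\paragraph{Groups}
Let $V$ be a quadratic space of dimension $2n+1\geq 3$, scaled to have trivial discriminant. These spaces give the pure inner forms of the split group $\SO(2n+1)$. Put
$$G=\GSpin(V),\qquad G^\sharp=\Spin(V)=\ker(\nu:G\to\Gm).$$
The center of $G$ is $\Gm$, on which $\nu(z)=z^2$, and $G/\Gm=\SO(V)$. The split form of $G$ is denoted by $G_n$, with $G_0=\Gm$. The quasisplit unitary group in $b$ variables is denoted by $U_b$. Let $e(V)$ be the Kottwitz sign. For non-archimedean $F$ there are two spaces $V$, distinguished by $e(V)$, and $\nu(G(F))=F^\times$.

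\paragraph{Representations}
For a character $\eta$ of $F^\times$ we write $\eta\pi=(\eta\circ\nu)\otimes\pi$, and likewise for functions and distributions. The central character is denoted by $\chi$, and test functions transform by $\chi^{-1}$ under $\Gm$. Trace formulas and elliptic inner products are taken modulo $\Gm$. Their numerical constants are therefore those of $\SO(V)$, whatever $\chi$ is. If $\chi=\alpha^2$, twisting by $\alpha$ identifies the whole theory with that of $\SO(V)$.

\subsection{Restriction of representations}
Let $\pi$ be an irreducible representation of $G(F)$. The group $X(\pi)=\{\eta:\eta\pi\simeq\pi\}$ consists of quadratic characters, as one sees from the central character. The isomorphisms $I_\eta:\eta\pi\to\pi$ form the group $S(\pi)$. Put
$$c_\pi(\eta,\omega)=I_\eta I_\omega I_\eta^{-1}I_\omega^{-1}\in\{\pm1\},\qquad \eta,\omega\in X(\pi).$$

\begin{theorem}[{\cite[Lemma 2.5 and Corollary 2.7]{HS12}}]\label{prop:Clifford}
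Under $S(\pi)\times G^\sharp(F)$ we have $\pi\simeq\bigoplus_\xi\xi\boxtimes\pi^\sharp_\xi$, where $\xi$ ranges over the irreducible representations of $S(\pi)$ on which $\C^\times$ acts by $z\mapsto z$. The $\pi^\sharp_\xi$ are irreducible and pairwise inequivalent.
\end{theorem}

Recall also that two irreducible representations of $G(F)$ have disjoint restrictions unless they are twists of each other.

The twisted character attached to $I_\omega$ is the non-zero distribution $\Theta_\pi[I_\omega](f)=\tr(\pi(f)I_\omega)$. Twisted characters of inequivalent representations are linearly independent. Since $\pi(\eta f)=I_\eta^{-1}\pi(f)I_\eta$, we have
\begin{equation}\label{eqn:eigen}
\eta\cdot\Theta_\pi[I_\omega]=c_\pi(\eta,\omega)\,\Theta_\pi[I_\omega].
\end{equation}

\subsection{L-parameters}\label{sec:parameters}
We have $\hat G=\GSp(W)$ and $\widehat{G^\sharp}=\GSp(W)/\C^\times$, where $W$ is a complex symplectic space of dimension $2n$. Let $\phi:\WD_F\to\GSp(W)$ be an L-parameter with similitude character $\chi$. For a representation $\tau$ of $\WD_F$ put $\tau^*=\chi\tau^\vee$. We call $\tau$ \emph{$\chi$-symplectic} (resp.\ \emph{$\chi$-orthogonal}) if it has a non-degenerate alternating (resp.\ symmetric) form with similitude character $\chi$. Set
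\begin{align*}
B_\phi&=\{g\in\Sp(W): g\phi g^{-1}=\eta_g\phi\text{ for some character }\eta_g\}, & \sB_\phi&=\pi_0(B_\phi),\\
A_\phi&=\{g\in B_\phi:\eta_g=1\}, & \sA_\phi&=\pi_0(A_\phi).
\end{align*}
Two parameters with the same $\chi$ are conjugate as soon as they are isomorphic as representations. Hence $g\mapsto\eta_g$ gives an exact sequence
$$1\to\sA_\phi\to\sB_\phi\to X(\phi)\to1,\qquad X(\phi)=\{\eta:\eta^2=1,\ \eta\phi\simeq\phi\}.$$

Let $(\phi_i)_{i\in I}$ be the distinct irreducible $\chi$-symplectic constituents of $\phi$, with multiplicities $m_i$. Then $A_\phi$ is the product of $\prod_i\mathrm{O}(m_i,\C)$ and a connected group. Thus $\sA_\phi=(\Z/2\Z)^I$, with generators $e_i$. We call $\phi$ discrete if $\phi=\bigoplus_i\phi_i$; then $A_\phi$ and $B_\phi$ are finite.

For a character $\epsilon$ of $\sA_\phi$, let $\sB_{\phi,\epsilon}$ be its stabilizer in $\sB_\phi$, with image $X(\phi,\epsilon)$ in $X(\phi)$. The dual counterpart of $c_\pi$ is the alternating pairing
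$$c_{\phi,\epsilon}(\eta_h,\eta_g)=\epsilon(hgh^{-1}g^{-1}),\qquad g,h\in\sB_{\phi,\epsilon}.$$

\begin{lemma}\label{prop:explicit}
Let $\eta,\omega\in X(\phi,\epsilon)$. Let $I(\eta,\omega)$ be the set of $i\in I$ such that $\eta\phi_i\simeq\omega\phi_i\simeq\phi_i$ and the two intertwining operators anticommute. Then
$$c_{\phi,\epsilon}(\eta,\omega)=\prod_{i\in I(\eta,\omega)}\epsilon(e_i)^{m_i}.$$
\end{lemma}
\begin{proof}
We may assume that $K=\langle\eta,\omega\rangle$ has order four, and choose $g,h$ separately on each $K$-orbit in $I$. On an orbit of size four, take commuting permutations of the summands. On an orbit of size two, lift one generator of $K$ to the exchange of the two summands, and the generator of the stabilizer to a diagonal operator $(y,y)$. These commute. On a fixed summand $\phi_i\otimes\C^{m_i}$, let $g,h$ act on the first factor. Their commutator is $\pm1$, and $-1\in\mathrm{O}(m_i,\C)$ has class $e_i^{m_i}$.
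\end{proof}

\section{Endoscopic transfer}\label{sec:transfer}
In this section $F$ may be archimedean, in which case $\chi$ is assumed to be a square.

\subsection{Stable characters}
The group $G_n$ is an elliptic endoscopic group of the twisted space
$$\tilde G_n=(\GL(2n)\times\Gm)\rtimes\theta,\qquad\theta(y,z)=(y^\star,z\det y),$$
where $y\mapsto y^\star$ is the pinned outer automorphism; see \cite{GT19}. A parameter $\phi$ gives a $\theta$-stable standard module $\pi_\phi\boxtimes\chi$. Let $\tilde\pi_\phi$ be its Whittaker-normalized extension.

Every test function on $G_n(F)$ is a transfer $\tilde f^{G_n}$. A function is called cuspidal if its regular non-elliptic orbital integrals vanish. Over a non-archimedean field, a cuspidal function is the transfer of a cuspidal $\tilde f$ whose transfers to all other endoscopic data vanish \cite[I.4.11]{MW16}.

\begin{theorem}[M{\oe}glin \cite{Moe14}, Arthur {\cite[Theorem 2.2.1]{Ar13}}]\label{prop:stable}
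For each $\phi$ there is a stable virtual character $S_\phi$ of $G_n(F)$ such that $S_\phi(\tilde f^{G_n})=\tr\tilde\pi_\phi(\tilde f)$. If $F$ is non-archimedean, the $S_\phi$ with $\phi$ discrete form a basis of the stable elliptic (essentially tempered) virtual characters.
\end{theorem}

For non-discrete $\phi$, the character $S_\phi$ is induced from a proper Levi subgroup. The $S_\phi$ together form a basis of all stable virtual characters. The character $\eta(z^2\det y)$ is $\theta$-invariant and matches $\eta\circ\nu$, so $S_{\eta\phi}=\eta S_\phi$. The analogous stable characters of $U_b$ are given by \cite[Theorem 3.2.1]{Mok15}.

\subsection{The data attached to a self-twist}\label{sec:data}
Let $x\in B_\phi$ with $x^4=1$, and put $\omega=\eta_x$. The element $x$ and the group
$$\mathcal H_x=\{(y,w)\in\hat G\times W_F: xyx^{-1}=\omega(w)y\}$$
define an endoscopic datum for $(G,\omega\circ\nu)$, through which $\phi$ factors. Let $2a$, $2a'$, $b$ be the dimensions of the eigenspaces $W_1$, $W_{-1}$, $W_{\sqrt{-1}}$ of $x$. The endoscopic group $H_x$ is as follows.
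\begin{itemize}
\item If $\omega=1$, then $H_x=(G_a\times G_{a'})/\Gm\times\GL(b)$.
\item If $\omega$ corresponds to a quadratic extension $E/F$, then $a=a'$ and
$$H_x=(\Res_{E/F}G_a\times U'_b)/\Res_{E/F}\Gm,\qquad U'_b=\{(y,z)\in U_b\times\Res_{E/F}\Gm:\det y=z/z^c\}.$$
Thus $H_x/\Gm=\Res_{E/F}\SO(2a+1)\times U_b$.
\end{itemize}
In the second case, twisting by a character of $z$ identifies the representations of $U'_b(F)$ on which $F^\times$ acts by $\chi$ with the representations of $U_b(F)$. Let $\tau_1,\tau_2$ be the representations of $\WD_E$ on $W_1$ and $W_{\sqrt{-1}}$. Then $\phi=\Ind_E^F(\tau_1\oplus\tau_2)$, and $\tau_1$ is $\chi_E$-symplectic. Moreover $\beta^{-1}\tau_2$ is the standard base change of a parameter of $U_b$, for any character $\beta$ of $E^\times$ extending $\chi\omega^b$. In both cases Theorem \ref{prop:stable} attaches to $\phi$ a stable character of $H_x(F)$.

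Dividing $\mathcal H_x$ by $\C^\times$ gives an ordinary endoscopic datum of $G^\sharp$. It is refined, in the sense of \cite{Ka16}, by the element $x\in\Sp(W)$. Fix a Whittaker datum for the split form of $G^\sharp$, and lift the pure inner twist $V$ to a rigid inner twist of that form. We normalize the transfer factor of $(G,\omega\circ\nu)$ so that its restriction to $G^\sharp$ is the factor of \cite[\S 5.3]{Ka16}. For $\omega=1$ this is the usual normalization for pure inner forms. Over a number field, with global choices, the product of the local factors is the canonical adelic factor \cite[Proposition 4.4.1]{Ka18}.

Define $\Theta^x_\phi$ to be $e(V)$ times the transfer to $G(F)$ of the stable character of $H_x(F)$ attached to $\phi$. From the normalization,
\begin{equation}\label{eqn:conj}
\Theta^{yxy^{-1}}_{y\phi y^{-1}}=\Theta^x_\phi\quad(y\in\Sp(W)),\qquad\Theta^{-x}_\phi=e(V)\,\Theta^x_\phi .
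\end{equation}
The datum attached to $x$ is the same for $\phi$ and $\eta\phi$. The algebraic character $\nu$ transfers to $H_x$ and takes equal values on matching elements. Hence, for every character $\eta$,
\begin{equation}\label{eqn:twist}
\Theta^x_{\eta\phi}=\eta\cdot\Theta^x_\phi .
\end{equation}

\begin{lemma}\label{prop:orthogonality}
Let $F$ be non-archimedean and $\chi$ unitary. The $\Theta^x_\phi$, for $\phi$ discrete up to equivalence and $x$ in a set of representatives of $A_\phi/\{\pm1\}$, are elliptic tempered virtual characters. They are orthogonal for the elliptic inner product, and $\|\Theta^x_\phi\|^2=|A_\phi|/2$.
\end{lemma}
\begin{proof}
This is the computation of \cite[\S 6.5]{Ar13}. Transfer preserves elliptic tempered virtual characters, and distinct data have orthogonal images. On each datum it is the projection to the equivariant part for the outer automorphisms, followed by a similitude whose ratio depends only on the datum (\cite{Ar96}, \cite[I.4.17 and XI]{MW16}).

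By the twisted orthogonality relations \cite{Wa18}, the $\tilde\pi_\phi$ are orthogonal of squared norm $2^{|I|}$. So the $S_\phi$ are orthogonal of squared norm $2^{|I|-1}$; the ratio can be read off from the Steinberg representation. This settles $x=\pm1$. Otherwise $x$ splits $\phi$ into two inequivalent parts, and the stable character of $H_x$ has squared norm $2^{|I|-2}$. Transfer multiplies this by $[Z(\hat H_x):Z(\hat G)]=2$.
\end{proof}

\subsection{Known character identities}
Let $g\in B_\phi$ and $\omega=\eta_g$. We are interested in identities of the form
\begin{equation}\label{eqn:identity}
\Theta^{ag}_\phi=\sum_\epsilon\epsilon(a)\,\Theta_{\pi(\phi,\epsilon)}[I_\epsilon],\qquad a\in A_\phi,\quad (ag)^4=1 .
\end{equation}
The sum is over the $g$-invariant characters of $\sA_\phi$ that belong to $V$, and $I_\epsilon:\omega\pi(\phi,\epsilon)\to\pi(\phi,\epsilon)$ is an isomorphism independent of $a$. For $g=1$ we require $I_\epsilon=1$. Over a non-archimedean field, $\epsilon$ belongs to $V$ when $\epsilon(-1)=e(V)$.

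In this subsection $\pi(\phi,\epsilon)$ denotes a standard module when $\phi$ is not tempered. Its Langlands quotient occurs once in it, and in no other standard module of the packet.

\begin{proposition}\label{prop:known}
The identity \eqref{eqn:identity} holds in the following cases. In each of them, every character $\epsilon$ belongs to exactly one $V$, and $e(V)=\epsilon(-1)$.
\begin{enumerate}
\item $\omega=1$ and $\chi$ is a square.
\item $\omega=1$ and $\phi$ is a sum of characters.
\item $F=\R$, $\omega$ is the sign character, and $\chi$ is a square.
\end{enumerate}
\end{proposition}
\begin{proof}
Transfer commutes with parabolic induction, so it is enough to apply the tempered theory on a Levi subgroup. Case 1 is the theorem of Arthur \cite[Theorem 2.2.1]{Ar13} and Ishimoto \cite{Is24} for $\SO(V)$, and of Shelstad \cite{She08} over archimedean fields.

In case 2 the group $A_\phi$ is connected and contains a maximal torus of $\Sp(W)$. We may assume that $ag$ and the image of $\phi$ lie in a common torus. Then each $\Theta^{ag}_\phi$ is the character of the principal series attached to $\phi$.

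In case 3 we use the ordinary character identities of $G^\sharp(\R)$ (\cite{She08}, \cite[\S 5.6]{Ka16}). They say that $\Theta^x_\phi|_{G^\sharp}=\sum_\rho\tr\rho(x)\,\Theta_{\pi^\sharp_\rho}$, where $\rho$ ranges over the irreducible representations of $\sB_\phi$ belonging to the rigid inner twist. Each $\phi_i$ is two-dimensional, hence fixed by $\omega$. Thus $\sA_\phi$ is central of index two in $\sB_\phi$, and the $\rho$ are characters.

Take $x\in A_\phi$ and compare with case 1. We find that $\pi(\phi,\epsilon)|_{G^\sharp}$ is the sum of the $\pi^\sharp_\rho$ with $\rho$ extending $\epsilon$. By \eqref{eqn:conj} and \eqref{eqn:twist}, $\pi(\phi,\epsilon)$ is fixed by $\omega$. So either $\omega\circ\nu$ is trivial on $G(\R)$ and there is one summand, or there are two summands with opposite values of $\rho(g)$. Let $I_\epsilon$ act on $\pi^\sharp_\rho$ by $\rho(g)$. Then \eqref{eqn:identity} holds on $\R^\times G^\sharp(\R)=\ker(\omega\circ\nu)$. Both sides vanish outside this subgroup, being $\omega$-equivariant under conjugation.
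\end{proof}

Finally, suppose that $F$ is non-archimedean, $V$ is split, and $\phi,\omega$ are unramified. Take the hyperspecial subgroup adapted to the Whittaker datum. By the fundamental lemma, valid in all residual characteristics \cite{LMW18}, every $\Theta^{ag}_\phi$ agrees on the spherical Hecke algebra with the character of the spherical representation attached to $\phi$.

\section{Global constructions}\label{sec:global}
Hecke characters $\dot\chi$ are assumed unitary, and are squares at the archimedean places. The letter $c$ stands for an infinitesimal character together with a family of Satake parameters at almost all places. We identify local components of isobaric representations with their parameters.

We use the stabilization in the following form \cite[X.8.1]{MW16}. The $c$-part of the discrete part of the (twisted) trace formula equals
$$\sum_H\iota(H)\sum_{c'\mapsto c}S^H_{\disc,c'}(f^H),$$
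where $H$ ranges over the elliptic endoscopic data.

\subsection{Stable multiplicities}
Let $L$ be $G_d$ with central character $\dot\chi$, or $U_d$, over a number field. Accordingly, \emph{self-dual} means $\psi\simeq\dot\chi\psi^\vee$ on $\GL(2d)$, or conjugate self-dual on $\GL(d)$ over the quadratic extension.

\begin{proposition}\label{prop:stable-mult}
Let $f=\prod_vf_v$ be a test function for $L$. If $L=G_d$ and $\dot\chi\neq1$, assume that $f$ is cuspidal at some finite place.
\begin{enumerate}
\item $S^L_{\disc,c}(f)=0$ unless $c=c(\psi)$ for a self-dual isobaric representation $\psi$.
\item Let $\psi$ be a sum of $r$ self-dual cuspidal representations. Suppose that $\psi_{v_0}$ is a discrete parameter of $L$ at some finite place $v_0$. Then every $\psi_v$ is a parameter of $L$, and
$$S^L_{\disc,c(\psi)}(f)=2^{1-r}\prod_vS_{\psi_v}(f_v).$$
\end{enumerate}
\end{proposition}
\begin{proof}
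For $U_d$ and for $\dot\chi=1$, this is contained in \cite[Theorem 5.1.2]{Mok15} and \cite[Theorem 4.1.2]{Ar13}. In the remaining case choose $\tilde f$ with transfer $f$, whose transfers to the other data vanish at the cuspidal place. The stabilization for $\tilde G_d$ becomes
\begin{equation}\label{eqn:twisted-GL}
I^{\tilde G_d}_{\disc,c}(\tilde f)=\tfrac12S^L_{\disc,c}(f).
\end{equation}
This gives the first assertion.

In the second, the summands of $\psi$ are distinct. By the Jacquet--Shalika theorem, a single Levi subgroup and a single regular Weyl element contribute to the left side, with coefficient $2^{-r}$. The operator that occurs is the action of $\theta$ on the Eisenstein series realizing $\psi$. It preserves the Whittaker coefficient, so the left side is $2^{-r}\prod_v\tr\tilde\pi_{\psi_v}(\tilde f_v)$.

The factor at $v_0$ is non-zero for a suitable cuspidal $f_{v_0}$. Hence, for $v\ne v_0$, the character of $\tilde\pi_{\psi_v}$ is the transfer of a stable combination of characters of $L$. Expand this combination in the $S_{\phi'}$. Linear independence of the twisted standard characters shows that $\psi_v$ is one of the $\phi'$, and the formula follows.
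\end{proof}

\subsection{Globalization}
\begin{lemma}\label{prop:fields}
Let $E/F$ be a quadratic extension of $p$-adic fields. There are a quadratic extension of number fields $\dot E/\dot F$ and a place $u$ with $\dot E_u/\dot F_u=E/F$, such that $\dot E/\dot F$ is unramified at every other finite place and is non-split at some real place.
\end{lemma}
\begin{proof}
Put $R=\Z[1/p]$. Choose $t_0$ with $F=\Q_p(t_0)$ and $E=F(\sqrt{t_0})$. There is $\kappa\in R^\times\cap(1+4R)$ such that $t_1=\kappa/N_{F/\Q_p}(t_0)$ lies in $\Z_p^\times\cap(1+4\Z_p)$. After perturbing $t_0$, the characteristic polynomial $Q_0$ of $(t_0,t_1)\in F\times\Q_p$ is separable. Let $d\geq2$ be its degree.

Consider the monic polynomials $Q$ of degree $d$ with $Q(0)=(-1)^d\kappa$ and $4^{-d}Q(1+4Y)\in R[Y]$. They form an affine space of dimension $d-1$ over $R$, on which $Q(-1)$ is not constant. Fix a large prime $\ell$. By strong approximation we can choose $Q$ close to $Q_0$ at $p$, irreducible modulo $\ell$, and with $Q(0)Q(-1)<0$.

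Let $t$ be a root, $\dot F=\Q(t)$ and $\dot E=\dot F(\sqrt t)$. Away from $p$, the element $t$ is a unit congruent to $1$ modulo $4$, so there is no ramification. By Krasner's lemma the two places above $p$ give $E/F$ and the unramified algebra $\Q_p[\sqrt{t_1}]$. Finally, $Q$ has a negative real root.
\end{proof}

\begin{lemma}\label{prop:cusp-forms}
Let $L$ be as in Proposition \ref{prop:stable-mult}. Let $T$ be a finite set of places containing the archimedean places and those where $L$ or $\dot\chi$ ramifies. At each $v\in T$ impose one of the following:
\begin{itemize}
\item a given discrete parameter, compatible with the unitary central character;
\item being a sum of characters, where $v$ is finite and $L$ is split at $v$;
\item no condition.
\end{itemize}
Let $w,w',w''\notin T$ be three places where $L$ is split. Then there is a self-dual cuspidal $\psi$ which satisfies these conditions, is unramified outside $T\cup\{w,w',w''\}$, and has parameters of $L$ as all its local components.
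\end{lemma}
\begin{proof}
We choose $f$ with $f(1)\neq0$ as follows. Where a discrete parameter is imposed, take a pseudo-coefficient of a discrete series representation occurring in its stable character and in no other. Such representations exist by \cite{Moe14,Mok15}, and by Langlands' classification over $\R$. Where a sum of characters is imposed, take a non-zero positive definite function in the Bernstein component of a character of the split torus whose inertial class has trivial stabilizer in the Weyl group.

At $w$ take a matrix coefficient of a supercuspidal representation whose parameter is irreducible on the Weil group. At $w'$ take an Euler--Poincar\'e function. For $U_d$ these two functions are restricted to $|\det|=1$. At $w''$ take a function with small support around $1$, modulo $\Gm$ if $L=G_d$. At the remaining places outside $T$ take the unit.

Apply the simple trace formula \cite[Theorem 7.1]{Ar88}. By \cite[Theorem 2]{Ko88}, the function $f_{w'}$ kills the non-semisimple classes and the transfers to proper endoscopic groups. Only finitely many semisimple classes meet the support of $f$, and shrinking $f_{w''}$ leaves only the identity. Thus $S^L_{\disc}(f)=I^L_{\disc}(f)\neq0$.

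Proposition \ref{prop:stable-mult} gives $\psi$ with $S^L_{\disc,c(\psi)}(f)\neq0$. In \eqref{eqn:twisted-GL}, or in its analogue for $U_d$, we may take for $\tilde f_w$ a twisted supercuspidal matrix coefficient. Hence $\psi_w$ is the chosen irreducible parameter and $\psi$ is cuspidal. The same proposition now gives $S_{\psi_v}(f_v)\neq0$ for all $v$, which forces the required conditions. For the second kind of condition, note that the chosen Bernstein component consists of irreducible principal series. So it meets no character induced from an elliptic character of a Levi subgroup other than the torus.
\end{proof}

Now let $\phi$ be a discrete parameter over $F$ with $\chi$ unitary. Put $A=A_\phi$ and fix $\omega\in X(\phi)$. If $\omega=1$, put $g=1$. Otherwise choose $g\in B_\phi$ above $\omega$. The orbits of $\omega$ on $I$ are then of three types.
\begin{itemize}
\item[(a)] A pair $\phi_i\oplus\omega\phi_i$. We choose $g$ so that it exchanges two copies of the space of $\phi_i$.
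\item[(b)] A fixed $\phi_i$ on which $g^2=1$. Then $\phi_i=\Ind_E^F\tau_i$, with $\tau_i$ irreducible and $\chi_E$-symplectic.
\item[(c)] A fixed $\phi_i$ on which $g^2=-1$. Then $\phi_i=\Ind_E^F\tau_i$, with $\beta^{-1}\tau_i$ an irreducible parameter of a unitary group.
\end{itemize}
Every $x\in Ag$ satisfies $x^4=1$.

\begin{proposition}\label{prop:globalization}
There are a number field $\dot F$, finite places $u,w_0$, a quadratic or trivial Hecke character $\dot\omega$, a Hecke character $\dot\chi$, and a sum $\dot\phi=\boxplus_{i\in I}\dot\phi_i$ of self-dual cuspidal representations, with the following properties.
\begin{enumerate}
\item The components of $\dot\phi$ are realized as parameters $\phi_v$ with values in $\GSp(W)$, such that $A\subset A_{\phi_v}$ and $g\phi_vg^{-1}=\dot\omega_v\phi_v$. At $u$ we recover $F,\omega,\phi$.
\item At $w_0$, the character $\dot\chi$ is a square, and $\phi_{w_0}$ is discrete and trivial on $\SU(2)$.
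\item At every $v\neq u,w_0$, either $v$ is finite and $\phi_v,\dot\omega_v$ are unramified, or Proposition \ref{prop:known} applies to $(\phi_v,g)$ and $(\phi_v,1)$.
\item Every $g$-invariant character of $A$ is a finite product $\prod_v\epsilon_v|_A$. Here the $v$ are places where Proposition \ref{prop:known} applies, different from $u,w_0$, and $\epsilon_v$ is a $g$-invariant character of $\sA_{\phi_v}$.
\end{enumerate}
If $\chi=1$, we can instead take $\dot\chi=1$ and omit $w_0$.
\end{proposition}
\begin{proof}
Assume first that $\omega\neq1$. Take $\dot E/\dot F$ from Lemma \ref{prop:fields}, with character $\dot\omega$, and fix a split finite place $v_1$. We call the non-split finite places other than $u$ inert. The compact group
$$\mathfrak o_u^\times\times\prod_{v\text{ inert}}\mathfrak o_v^\times\times\prod_{\text{other }v\neq v_1}\{\pm1\}$$
embeds in the idele class group. Extend the character that is $\chi$ on the first factor and trivial on the others, and adjust by an imaginary power of the norm. This gives $\dot\chi$ with $\dot\chi_u=\chi$, unramified at the inert places, and a square at all $v\neq u,v_1$. In the same way we extend $\dot\chi$ and $\dot\chi\dot\omega$ to unitary Hecke characters $\dot\beta$ of $\dot E$ that are unramified at the inert places.

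Choose an inert place $w_0$. For each orbit $o$ of type (a) or (b), choose a split place $v_o\neq v_1$ at which all these characters are unramified, with different places for different orbits. We apply Lemma \ref{prop:cusp-forms} once for each orbit:
\begin{itemize}
\item to $\phi_i$ over $\dot F$, in type (a);
\item to $\tau_i$ over $\dot E$ with the character $\dot\chi_{\dot E}$, in type (b);
\item to $\beta^{-1}\tau_i$ on a unitary group, in type (c).
\end{itemize}
The auxiliary places are taken above new split places. The orbit contributes $\dot\phi_i\boxplus\dot\omega\dot\phi_i$ to $\dot\phi$ in type (a), and the automorphic induction \cite{AC89} of $\dot\tau_i$ otherwise. We impose the following further conditions.

Above $v_1$ we ask for sums of characters. At $w_0$ we prescribe sums of two-dimensional representations induced from ramified quadratic extensions in types (a) and (b), and sums of characters in type (c). We take them in general position, so that $\phi_{w_0}$ is a sum of distinct irreducible $\dot\chi_{w_0}$-symplectic representations.

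At $v_o$ we ask that the representation attached to $o$ be a twist of the Steinberg representation. In type (b) we ask this at one place above $v_o$, and leave the other unramified. The other orbits are unramified at $v_o$. Finally, we treat type (c) last. At a non-split real place $v_\infty$ we prescribe discrete parameters with distinct large weights, so that each resulting two-dimensional constituent has multiplicity one in $\phi_{v_\infty}$.

Let $e_i$ act by $-1$ on the space of $\dot\phi_{i,v}$. The element $g$ is the exchange in type (a), and acts by opposite scalars on the two halves of the induced representation in types (b) and (c). This gives the first property. The second and third hold by construction.

The $g$-invariant characters of $A$ are generated by the characters $\epsilon_o$, where $\epsilon_o(e_i)=-1$ exactly when $i\in o$. In types (a) and (b), the group $\sA_{\phi_{v_o}}$ has order two, and its non-trivial character restricts to $\epsilon_o$. In type (c), take the character of $\sA_{\phi_{v_\infty}}$ that is non-trivial on exactly one constituent, belonging to $o$. This proves the fourth property.

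If $\omega=1$, take any $\dot F$ with $\dot F_u=F$ and put $\dot\omega=1$. Regard all places as split, choose $w_0$ where $\dot\chi$ is unramified, and treat each $\phi_i$ as in type (a) without its partner. If $\chi=1$, the construction works with $\dot\chi=1$ and without $v_1,w_0$.
\end{proof}

\subsection{Comparison of trace formulas}
Let $\dot V$ be a quadratic space of dimension $2n+1$ and trivial discriminant over $\dot F$. Let $R_{\dot\phi}$ be the $c(\dot\phi)$-part of the discrete spectrum of $\GSpin(\dot V)$ with central character $\dot\chi$. Multiplication by $\dot\omega\circ\nu$ is an invertible operator $J_g$ on $R_{\dot\phi}$. Put $J_1=1$.

\begin{proposition}\label{prop:comparison}
Suppose that $\dot\chi=1$, or that $f_{w_0}$ is a supercuspidal matrix coefficient. For $h\in\{1,g\}$ we have
\begin{equation}\label{eqn:global}
\tr\big(R_{\dot\phi}(f)J_h\big)=\frac1{|A|}\sum_{a\in A}\prod_v\Theta^{ah}_{\phi_v}(f_v).
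\end{equation}
\end{proposition}
\begin{proof}
Proper Levi subgroups do not contribute to the $c(\dot\phi)$-part of the trace formula. This is clear in the presence of a supercuspidal matrix coefficient. If $\dot\chi=1$, a contribution would give $\dot\phi=\tau\boxplus\tau^\vee\boxplus\psi$ with $\tau\neq0$, by the weak transfer for odd orthogonal groups \cite{Ar13,Shi24}. This is impossible because the $\dot\phi_i$ are distinct and self-dual. So the left side of \eqref{eqn:global} is the whole $c(\dot\phi)$-part.

We compute the endoscopic side with Proposition \ref{prop:stable-mult}. It applies because transfer preserves cuspidality at $w_0$. The signs $e(\dot V_v)$ have product one.

Let $h=1$. The elliptic data are the groups $(G_a\times G_{a'})/\Gm$. The contributing parameters are the decompositions of $\dot\phi$ into two partial sums, indexed by $A/\{\pm1\}$. The trivial decomposition has coefficient $2^{1-|I|}$. Any other has coefficient $\frac12\cdot2^{2-|I|}$; when $a=a'$ it occurs twice, with $\iota=\frac14$. This gives \eqref{eqn:global}.

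Let $h=g$ and $\omega\neq1$. A datum is given by a semisimple $s\in\Sp(W)$ conjugate to $-s$, with group $\mathcal H_s$. An eigenvalue $\lambda$ with $\lambda^4\neq1$ yields a Galois-fixed torus in the center of $\hat H$ that is not central in $\hat G$. So the elliptic data are those of \S\ref{sec:data}, one for each $(a,b)$ with $2a+b=n$. Let $k$ be the number of non-zero integers among $a,b$. The outer automorphism group of the datum has order two. The Tamagawa numbers of $\SO(\dot V)$ and $H/\Gm$ are $2$ and $2^k$. Hence $\iota(H)=2^{-k}$.

A contributing parameter of $H$ is a pair $(\psi_1,\psi_2)$ of isobaric representations over $\dot E$ with
$$\psi_1\simeq\dot\chi_{\dot E}\psi_1^\vee,\qquad\psi_2^c\simeq\dot\chi_{\dot E}\psi_2^\vee,\qquad\psi_1\boxplus\psi_2\boxplus\psi_1^c\boxplus\psi_2^c=\dot\phi_{\dot E}.$$
Thus $\psi_1\boxplus\psi_2$ has exactly one cuspidal summand for each orbit. In type (a) it is the base change of $\dot\phi_i$, which may lie in $\psi_1$ or in $\psi_2$. In types (b) and (c) it is $\dot\tau_i$ or $\dot\tau_i^c$. These two are distinct, so the duality conditions place the summand in $\psi_1$ in type (b), and in $\psi_2$ in type (c).

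If $r$ is the number of orbits, there are therefore $2^r$ pairs, all discrete at $u$. They correspond to the $A$-conjugacy classes of elements $x\in Ag$. The choice in type (a) is the sign of $x^2$ on the orbit, and in the other types it is the sign of $xg^{-1}$. The pair attached to $x$ localizes to the parameter attached to $(\phi_v,x)$ in \S\ref{sec:data}. Its coefficient is $2^{-k}\cdot2^{k-r}=2^{-r}$. Since each class has $|A|/2^r$ elements, we obtain \eqref{eqn:global}.
\end{proof}

\section{Character identities for the discrete series}\label{sec:identities}
In this section $\phi$ is discrete. By \eqref{eqn:twist} we may assume in the proofs that $\chi$ is unitary. For $h\in B_\phi$ and a character $\epsilon$ of $A=A_\phi$, put
$$D^h_{\phi,\epsilon}=\frac1{|A|}\sum_{a\in A}\epsilon(a)\,\Theta^{ah}_\phi .$$

\subsection{Ordinary endoscopy}\label{sec:ordinary}
We first explain how to extract local information from \eqref{eqn:global}. Let $\epsilon$ be $g$-invariant with $\epsilon(-1)=e(V)$. Write $\epsilon=\prod_v\epsilon_v|_A$ as in Proposition \ref{prop:globalization}, and put $\epsilon_v=1$ at the remaining places $v\neq u$. Each $\epsilon_v$ belongs to a space $V_v$, and $e(V)\prod_{v\neq u}e(V_v)=1$. So there is a global space $\dot V$ with these localizations and with $\dot V_u=V$.

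Let $\Pi_v$ be the Langlands quotient of $\pi(\phi_v,\epsilon_v)$, and $\Pi^u=\bigotimes_{v\neq u}\Pi_v$. The representation $\Pi_{w_0}$ is supercuspidal, by M{\oe}glin's criterion for split orthogonal groups (see \cite{Xu17}). We take for $f_{w_0}$ a matrix coefficient isolating it. Let $M=\Hom(\Pi^u,R_{\dot\phi})$ be the multiplicity space, an admissible unitary representation of $G(F)$.

Take $h=1$ in \eqref{eqn:global}, insert the known identities at $v\neq u$, and compare the coefficients of $\Pi^u$. In the term indexed by $a$ this coefficient is $\prod_v\epsilon_v(a)=\epsilon(a)$. Hence
\begin{equation}\label{eqn:M}
\Theta_M=D^1_{\phi,\epsilon}.
\end{equation}

\begin{proposition}\label{prop:GSpin}
If $\epsilon(-1)=e(V)$, then $D^1_{\phi,\epsilon}$ is the character of an essentially square-integrable representation $\pi(\phi,\epsilon)$. The map $(\phi,\epsilon)\mapsto\pi(\phi,\epsilon)$ is a bijection from the conjugacy classes of such pairs onto the essentially square-integrable representations of $G(F)$. Moreover $\pi(\eta\phi,\epsilon)=\eta\,\pi(\phi,\epsilon)$ for every character $\eta$.
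\end{proposition}
\begin{proof}
Apply \eqref{eqn:M} with $\omega=1$. It shows that the elliptic tempered virtual character $D^1_{\phi,\epsilon}$ has non-negative integer coefficients.

A non-discrete element of Arthur's elliptic basis is attached to a non-trivial element of an $R$-group. The sum of its coefficients, weighted by the multiplicities in the corresponding induced representation, is zero. So a combination with non-negative coefficients involves only discrete series. By Lemma \ref{prop:orthogonality} the $D^1_{\phi,\epsilon}$ are orthonormal. They are therefore distinct irreducible characters.

By \eqref{eqn:conj}, $D^1_{\phi,\epsilon}=0$ if $\epsilon(-1)\neq e(V)$. Fourier inversion gives \eqref{eqn:identity} for $g=1$. Now let $f$ be a pseudo-coefficient of any discrete series representation $\pi$. Since $f(1)\neq0$ and evaluation at $1$ is stable \cite{Ko88}, the transfer of $f$ to $G_n$ is non-zero. It is cuspidal, so Theorem \ref{prop:stable} gives a discrete $\phi$ with $\Theta^1_\phi(f)\neq0$. Thus $\pi$ is one of the $\pi(\phi,\epsilon)$. The last assertion follows from \eqref{eqn:twist}.
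\end{proof}

When $\chi$ is a square, this is the parametrization of \cite{Ar13,Is24}. The equivariance under twists implies $X(\pi(\phi,\epsilon))=X(\phi,\epsilon)$.

\subsection{Twisted endoscopy}
\begin{theorem}\label{prop:twisted}
The identity \eqref{eqn:identity} holds for every discrete $\phi$, every $g\in B_\phi$, and both spaces $V$.
\end{theorem}
\begin{proof}
The assertion depends only on the coset $Ag$, and we may assume $\omega=\eta_g\neq1$. By \eqref{eqn:conj}, $D^g_{\phi,\epsilon}$ vanishes unless $\epsilon$ is $g$-invariant and $\epsilon(-1)=e(V)$. For such $\epsilon$, put $\pi=\pi(\phi,\epsilon)$. By Fourier inversion we must show that $D^g_{\phi,\epsilon}$ is a non-zero multiple of $\Theta_\pi[I_\omega]$.

Globalize $(\phi,g)$, and define $\Pi^u$ and $M$ as in \S\ref{sec:ordinary}. By \eqref{eqn:M} and Proposition \ref{prop:GSpin}, we have $M\simeq\pi$. In other words, $\pi\otimes\Pi^u$ is the only constituent of $R_{\dot\phi}$ with component $\Pi^u$ away from $u$, and it has multiplicity one. It is fixed by $\dot\omega$, so $J_g$ preserves its space. There $J_g$ acts as a tensor product of local isomorphisms.

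Suppose that \eqref{eqn:identity} is known for $(\phi_v,g)$ at all places $v\neq u$ other than the unramified ones, where we use spherical functions. Take $h=g$ in \eqref{eqn:global} and compare the coefficients of the twisted character of $\Pi^u$. On the left we get a non-zero multiple of $\Theta_\pi[I_\omega]$. On the right we get a non-zero multiple of $D^g_{\phi,\epsilon}$. This is the required statement.

We apply this argument twice. First let $\chi=1$, and use the globalization with $\dot\chi=1$ and without $w_0$. Proposition \ref{prop:known} supplies the identities away from $u$. This proves the theorem for $\chi=1$ over every $p$-adic field, and by \eqref{eqn:twist} for every square $\chi$.

For general $\chi$, use the globalization with $w_0$. The only additional identity needed is the one at $w_0$. There $\phi_{w_0}$ is discrete and $\dot\chi_{w_0}$ is a square, so it has just been proved.
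\end{proof}

\subsection{Commutators}
\begin{corollary}\label{prop:comm-discrete}
For $\phi$ discrete and $\pi=\pi(\phi,\epsilon)$, we have $c_\pi=c_{\phi,\epsilon}$.
\end{corollary}
\begin{proof}
Let $g,h\in\sB_{\phi,\epsilon}$, and put $\omega=\eta_g$, $\eta=\eta_h$. By \eqref{eqn:twist} and \eqref{eqn:conj},
$$\eta\cdot\Theta^x_\phi=\Theta^x_{h\phi h^{-1}}=\Theta_\phi^{h^{-1}xh},\qquad x\in Ag .$$
Conjugation by $h$ preserves $Ag$. Since $\epsilon$ is $h$-invariant,
$$\epsilon(hxh^{-1}g^{-1})=\epsilon(xg^{-1})\,\epsilon(hgh^{-1}g^{-1}).$$
Consequently
$$\eta\cdot D^g_{\phi,\epsilon}=\frac1{|A|}\sum_{x\in Ag}\epsilon(hxh^{-1}g^{-1})\,\Theta^x_\phi=c_{\phi,\epsilon}(\eta,\omega)\,D^g_{\phi,\epsilon}.$$
By Theorem \ref{prop:twisted}, $D^g_{\phi,\epsilon}$ is a non-zero multiple of $\Theta_\pi[I_\omega]$. Now compare with \eqref{eqn:eigen}.
\end{proof}

\section{Parabolic induction}\label{sec:induction}
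Write $V=V'\oplus V_0$, where $V'$ is a sum of hyperbolic planes. Let $\pi_0=\pi(\phi_0,\epsilon_0)$ be a unitary discrete series representation of $\GSpin(V_0)$ with central character $\chi$. We allow $\dim V_0=1$. In that case $\phi_0=0$, $\pi_0=\chi$, the group $X(\pi_0)$ consists of all quadratic characters, and $c_{\pi_0}=1$. Representations of general linear groups are identified with their parameters, and $\rtimes$ denotes normalized induction.

\subsection{Plancherel measures}
\begin{lemma}\label{prop:mu}
Let $\tau$ be a unitary discrete series representation of $\GL(d,F)$. Harish-Chandra's $\mu$-function vanishes at $\tau\boxtimes\pi_0$ if and only if $\tau$ is $\chi$-orthogonal or is a constituent of $\phi_0$.
\end{lemma}
\begin{proof}
Put $\gamma_\tau(s)=\gamma(s,\tau\otimes\phi_0^\vee)\,\gamma(2s,\mathrm{Sym}^2\tau\otimes\chi^{-1})$. Let $\gamma_\tau^\vee$ be the same product for the dual representations. It suffices to show that $\mu(\tau|\det|^s\boxtimes\pi_0)$ and $\gamma_\tau(s)\gamma_\tau^\vee(-s)$ have the same zeros and poles. We follow Shahidi's global argument \cite{Sha90}.

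Both sides are multiplicative, so we may assume $\tau$ supercuspidal. Embed it in a cuspidal representation that is unramified at all other finite places \cite[Proposition 5.1]{Sha90}. By \eqref{eqn:M}, $\pi_0\otimes\Pi^u$ is automorphic, and it is cuspidal because of $\Pi_{w_0}$.

At each $v\neq u$ the corresponding local formula is known. Indeed, either $\Pi_v$ is a constituent of a principal series, or it is a twist of a representation of $\SO(V_v)$, to which \cite[\S 2.3]{Ar13} and \cite{Is24} apply. Compare the functional equation of the global intertwining operator with those of the two L-functions. This gives the formula at $u$, with Shahidi's factor for the symmetric square. That factor agrees with the Galois one up to a root of unity \cite{He10}.
\end{proof}

\subsection{Self-twists of induced representations}
Let $L\simeq\prod_j\GL(d_j)\times\Gm$ be a Levi subgroup of $\GSpin(V')$. Then $(L\times\GSpin(V_0))/\Gm$ is the Levi component of a parabolic subgroup $P$ of $G$. Let $\tau$ be an irreducible tempered representation of $L(F)$ on which $\Gm$ acts by $\chi$, and put $\sigma=\tau\boxtimes\pi_0$.

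Consider pairs $(\eta,w)$, where $\eta\in X(\pi_0)$, the element $w$ lies in the Weyl group of $L$ in $\GSpin(V')$, and there is an isomorphism $i:\eta\tau\to\tilde w\tau$. We take the representative $\tilde w$ in $\Spin(V')$, so that it centralizes $\GSpin(V_0)$. Following \cite[\S 4.2]{CL14}, define
$$T(\eta,w)=r_P(\tilde w,\sigma)^{-1}\circ I^G_P(i\otimes I_\eta)\circ m_\eta\;:\;\eta I^G_P(\sigma)\longrightarrow I^G_P(\sigma).$$
Here $m_\eta$ multiplies functions by $\eta\circ\nu$, and $r_P(\tilde w,\sigma):I^G_P(\sigma)\to I^G_P(\tilde w\sigma)$ is the normalized intertwining operator. We choose normalizing factors that are invariant under unitary twists \cite[\S 3.3]{CL14}.

\begin{lemma}\label{prop:induced-comm}
If $w_1$ and $w_2$ commute, the commutator of $T(\eta_1,w_1)$ and $T(\eta_2,w_2)$ is the scalar $c_{\pi_0}(\eta_1,\eta_2)$.
\end{lemma}
\begin{proof}
The operators $r_P$ are multiplicative in $\tilde w$, functorial in $\sigma$, and compatible with the $m_\eta$. So the two products are again given by the defining formula, with the data
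$$(\tilde w_2\tilde w_1,\ i_1i_2\otimes I_{\eta_1}I_{\eta_2})\qquad\text{and}\qquad(\tilde w_1\tilde w_2,\ i_2i_1\otimes I_{\eta_2}I_{\eta_1}).$$
The two representatives differ by an element of $L(F)$. By Schur's lemma the commutator is $\kappa\,c_{\pi_0}(\eta_1,\eta_2)$, where the scalar $\kappa$ is computed from $\tau$ and the $(\eta_j,\tilde w_j,i_j)$ alone.

To evaluate $\kappa$ we may therefore take $\dim V_0=1$. Then $\sigma$ is generic, and the Whittaker functionals on $I^G_P(\sigma)$ form a line. Both operators preserve this line, so $\kappa=1$.
\end{proof}

\subsection{General parameters}
From now on $\pi(\phi,\epsilon)$ always denotes an irreducible representation.

\begin{proposition}\label{prop:general}
The bijection of Proposition \ref{prop:GSpin} extends to a bijection from the conjugacy classes of all pairs $(\phi,\epsilon)$ with $\epsilon(-1)=e(V)$ onto the irreducible representations of $G(F)$. It is compatible with the classifications of Harish-Chandra and Langlands, and satisfies
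$$\pi(\eta\phi,\epsilon)=\eta\,\pi(\phi,\epsilon),\qquad X(\pi(\phi,\epsilon))=X(\phi,\epsilon),\qquad c_{\pi(\phi,\epsilon)}=c_{\phi,\epsilon}.$$
\end{proposition}
\begin{proof}
\emph{Tempered packets.} Let $\phi$ be bounded. Write $\phi=\phi_0\oplus\bigoplus_j(\tau_j\oplus\tau_j^*)$, where $\phi_0$ is the sum of the $\phi_i$ with $m_i$ odd and the $\tau_j$ are irreducible. Let $I'=\{i\in I:m_i\text{ even}\}$. Then $\sA_\phi=\sA_{\phi_0}\times(\Z/2\Z)^{I'}$. The packet of $\phi$ consists of the constituents of the representations $(\boxtimes_j\tau_j)\rtimes\pi(\phi_0,\epsilon_0)$.

By Lemma \ref{prop:mu}, the $R$-group is $(\Z/2\Z)^{I'}$. It is generated by one sign change $w_i$ for each $i\in I'$, acting on a block equal to $\phi_i$. These blocks have even size, so the $w_i$ come from $\GSpin(V')$. The operators $T(1,w_i)$ commute by Lemma \ref{prop:induced-comm}. Hence the induced representation has $2^{|I'|}$ inequivalent constituents, which are their joint eigenspaces.

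In particular $\phi_i\rtimes\pi_0$ has two constituents. If $\eta$ fixes $\phi_i$ and $\pi_0$, then $T(\eta,1)$ commutes with $T(1,w_i)$, so $\eta$ fixes each constituent. We can therefore name the constituents $\pi^\pm(\phi_i,\pi_0)$ compatibly with all twists, by making one choice in each orbit. Define $\pi(\phi,\epsilon)$ to be the constituent which, for each $i\in I'$, occurs in the representation induced from $\pi^{\epsilon(e_i)}(\phi_i,\pi_0)$ and the remaining blocks. Here $\epsilon_0=\epsilon|_{\sA_{\phi_0}}$. This is a bijection onto the tempered dual and it commutes with twists. Hence $X(\pi)=X(\phi,\epsilon)$.

\emph{Commutators.} Let $K=\langle\eta,\omega\rangle\subset X(\pi)$, which we may assume to have order four. It fixes $\pi_0$. Lemma \ref{prop:explicit} gives $c_{\phi,\epsilon}(\eta,\omega)=c_{\phi_0,\epsilon_0}(\eta,\omega)$. By Corollary \ref{prop:comm-discrete}, it remains to show that $c_\pi(\eta,\omega)=c_{\pi_0}(\eta,\omega)$.

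We regroup the blocks. Put all the $\tau_j$ with $\tau_j\simeq\tau_j^*$ into a single tempered block; it is fixed by $K$. Let $\Sigma$ be the set of the remaining isotypic components of $\phi$ that are not fixed by $*$. Take one block from each pair $\{\delta,\delta^*\}$ in $\Sigma$. The action of $K$ on $\Sigma$ gives commuting signed permutations $w_\eta,w_\omega$ of the blocks, with $\eta\tau\simeq w_\eta\tau$ and $\omega\tau\simeq w_\omega\tau$.

We check that they come from $\GSpin(V')$. An irreducible representation of odd dimension has no non-trivial quadratic self-twist, as its determinant shows. So $K$ acts freely on the odd-dimensional members of $\Sigma$, and thus by even permutations. This means that $w_\eta$ and $w_\omega$ each change the sign of an even number of blocks of odd size, as required.

By Lemma \ref{prop:induced-comm}, the operators $T(\eta,w_\eta)$ and $T(\omega,w_\omega)$ have commutator $c_{\pi_0}(\eta,\omega)$. They preserve the subspace $\pi$, because the induced representation is multiplicity-free and $K$ fixes $\pi$. This proves the tempered case.

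\emph{Langlands quotients.} Up to an unramified twist, a general $\pi$ is the Langlands quotient of a representation induced from essentially tempered $\tau_1,\dots,\tau_k$, with distinct positive exponents, and a tempered $\pi_t=\pi(\phi_t,\epsilon)$. Put $\phi=\phi_t\oplus\bigoplus_j(\tau_j\oplus\tau_j^*)$. Then $\sA_\phi=\sA_{\phi_t}$, and we set $\pi(\phi,\epsilon)=\pi$.

A character fixes $\pi$ if and only if it fixes $\pi_t$ and each $\tau_j$. The self-twist operators of the generic representations $\tau_j$ commute, by uniqueness of Whittaker models. Inducing the operators and passing to the quotient shows that $c_\pi$ is the restriction of $c_{\pi_t}$. By Lemma \ref{prop:explicit}, the same holds on the dual side.
\end{proof}

\section{The correspondence for the spin groups}\label{sec:spin}
\subsection{The main theorem}
Every L-parameter $\phi^\sharp$ of $G^\sharp$ lifts to an L-parameter $\phi$ of $G$, uniquely up to twist \cite{Lab85}. The groups $\sA_\phi\subset\sB_\phi$ do not depend on the lifting. Define $\Pi_{\phi^\sharp}$ to be the set of irreducible constituents of the restrictions $\pi(\phi,\epsilon)|_{G^\sharp}$. Let $\Pi(\sB_\phi,V)$ be the set of irreducible representations of $\sB_\phi$ on which $-1$ acts by $e(V)$.

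\begin{theorem}\label{prop:main}
Let $F$ be a non-archimedean local field of characteristic zero, let $V$ be a quadratic space of odd dimension at least three, and put $G=\GSpin(V)$, $G^\sharp=\Spin(V)$.
\begin{enumerate}
\item For $\pi=\pi(\phi,\epsilon)$ there is a homomorphism $\Lambda$, unique up to $\Hom(X(\pi),\C^\times)$, which makes the following diagram commute:
$$\xymatrix{
1\ar[r]&\sA_\phi\ar[r]\ar[d]_{\epsilon}&\sB_{\phi,\epsilon}\ar[r]\ar[d]^{\Lambda}&X(\phi,\epsilon)\ar[r]\ar@{=}[d]&1\\
1\ar[r]&\C^\times\ar[r]&S(\pi)\ar[r]&X(\pi)\ar[r]&1 .}$$
\item The sets $\Pi_{\phi^\sharp}$ partition the irreducible representations of $G^\sharp(F)$. There are bijections
$$\Pi(\sB_\phi,V)\longrightarrow\Pi_{\phi^\sharp},\qquad\rho\longmapsto\pi^\sharp(\phi^\sharp,\rho),$$
for which the Adler--Prasad formula \eqref{eqn:AP} holds for all $\epsilon$ and $\rho$.
\item Let $Z$ be the radical of the pairing $c_{\phi,\epsilon}$ computed in Lemma \ref{prop:explicit}. Then $\pi(\phi,\epsilon)|_{G^\sharp}$ has $|Z|$ distinct constituents, each of multiplicity $[X(\phi,\epsilon):Z]^{1/2}$.
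\item If $\phi^\sharp$ is discrete, then $\sum_\rho\dim\rho\cdot\Theta_{\pi^\sharp(\phi^\sharp,\rho)}$ is stable.
\end{enumerate}
\end{theorem}
\begin{proof}
The push-forward of the top row by $\epsilon$ is a central extension of $X(\pi)$ by $\C^\times$, with commutator pairing $c_{\phi,\epsilon}$. Central extensions of a finite abelian group by $\C^\times$ are classified by their commutator pairings. So the first assertion follows from Proposition \ref{prop:general}.

The sets $\Pi_{\phi^\sharp}$ form a partition because the parametrization for $G$ commutes with twists. For the same reason, $\pi(\phi,\epsilon)$ and $\pi(\phi,\epsilon')$ have isomorphic restrictions if $\epsilon,\epsilon'$ are conjugate under $\sB_\phi$, and disjoint restrictions otherwise. Choose one $\epsilon$ in each orbit with $\epsilon(-1)=e(V)$, and a homomorphism $\Lambda$ for it. By Clifford theory,
$$\xi\longmapsto\rho=\Ind_{\sB_{\phi,\epsilon}}^{\sB_\phi}(\xi\circ\Lambda)$$
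is a bijection from the representations $\xi$ of Theorem \ref{prop:Clifford} onto the irreducible representations of $\sB_\phi$ containing $\epsilon$. Put $\pi^\sharp(\phi^\sharp,\rho)=\pi^\sharp_\xi$. Both sides of \eqref{eqn:AP} equal $\dim\xi$ for the characters in the orbit of $\epsilon$, and both vanish for the others. This proves the second assertion.

By the Stone--von Neumann theorem there are $|Z|$ representations $\xi$, each of dimension $[X(\pi):Z]^{1/2}$. This is the third assertion. Finally, by \eqref{eqn:AP} the sum in the fourth assertion is the restriction of the stable character $\Theta^1_\phi=\sum_\epsilon\Theta_{\pi(\phi,\epsilon)}$.
\end{proof}

\begin{remark}
For non-discrete tempered $\phi$ we chose the signs of the constituents $\pi^\pm(\phi_i,\pi_0)$. The proof uses only that the labelling commutes with twists and that $\pi(\phi,\epsilon)$ has discrete part $\pi(\phi_0,\epsilon_0)$. So the theorem holds for every labelling with these two properties. This includes the labelling of \cite{Ar13,Is24} when $\chi=1$, which gives the Adler--Prasad formula for the isogeny $\Spin(V)\to\SO(V)$.
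\end{remark}

\begin{remark}\label{rem:limits}
Changing $\Lambda$ permutes the constituents of $\pi|_{G^\sharp}$ by conjugation under $G(F)$. For discrete $\phi$, one expects that the operators $I_\epsilon$ of Theorem \ref{prop:twisted}, viewed as a function of $g$, give a preferred choice of $\Lambda$. We have not proved that this function is multiplicative. Thus for $g\notin A_\phi$ we obtain the endoscopic character identity of $\Spin(V)$ only up to a non-zero scalar on each $G(F)$-orbit in the packet. Spin groups of even dimension are not treated here.
\end{remark}

\subsection{Examples}
\begin{example}
Suppose that $p$ is odd, and let $\eta,\omega$ generate the group of quadratic characters of $F^\times$. The restriction of $\pi(\phi,\epsilon)$ is multiplicity-free, unless $\eta$ and $\omega$ both fix $(\phi,\epsilon)$ and
$$\prod_{i\in I(\eta,\omega)}\epsilon(e_i)^{m_i}=-1 .$$
In that case it is twice an irreducible representation. For $n=1$ and $V$ anisotropic, this recovers the multiplicity two found in \cite{LL79} for the quaternions of norm one.
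\end{example}

\begin{example}
We construct higher multiplicities on split groups. Let $K$ be a group of $4^k$ quadratic characters of $F^\times$, corresponding to an extension $F'/F$. Write $K$ as a product of $k$ groups of order four. For each factor take an irreducible two-dimensional representation of $W_F$ having that group of self-twists, and let $\phi_1$ be their tensor product. It is irreducible, its group of self-twists is $K$, and the commutator pairing on $K$ is non-degenerate. Each tensor factor preserves both an alternating and a symmetric form up to scalars. Hence $\phi_1$ is $\chi$-symplectic for some $\chi$.

Choose an intermediate field $F''$ with $[F':F'']=2$. Let $\mu$ be a character of $F'^\times$ with trivial stabilizer in $\mathrm{Gal}(F'/F)$ and with $\det\Ind_{F'}^{F''}\mu=\chi\circ N_{F''/F}$. Then $\phi_2=\Ind_{F'}^F\mu$ is irreducible and $\chi$-symplectic. It is fixed by $K$, and the intertwining operators are diagonal, so they commute.

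Put $\phi=\phi_1\oplus\phi_2$, so that $2n=2^k+4^k$. The packet of the split group $G_n$ has two members, with $(\epsilon(e_1),\epsilon(e_2))=(1,1)$ and $(-1,-1)$. Both have $K$ as their group of self-twists. By Theorem \ref{prop:main}, the first restricts to a sum of $4^k$ inequivalent representations, while the second restricts to $2^k$ copies of a single one.

For $k=1$ this gives, over every $p$-adic field, a discrete packet of the split group $\Spin(7)$ with five elements, indexed by the representations of a non-abelian group of order eight. Over extensions of $\Q_2$ of large degree, $k$ can be arbitrarily large.
\end{example}

\end{document}
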